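# Finite generation for diffeomorphism groups in odd dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a compact smooth manifold of odd dimension $d\ge5$ with finite fundamental group. We prove that the higher homotopy groups of $B\mathrm{Diff}_\partial(M)$ are finitely generated. This removes the exceptions $d=5,7$ from Kupers' finiteness theorem for discs. It also proves the odd-dimensional statement expected by Bustamante, Krannich and Kupers, and extends it to dimension 5.

## 1. Introduction

**Previous results.** Kupers [Ku1] proved that $B\mathrm{Diff}_\partial(D^d)$ has finitely generated homotopy groups for $d\ne4,5,7$. He deduced finiteness results for closed 2-connected manifolds of these dimensions. The same exceptions appear in his 2025 survey [Ku2, Theorem 5.2].

Bustamante, Krannich and Kupers [BKK] proved finite generation for all manifolds of *even* dimension $d\ge6$ with finite fundamental group. They state the expectation that their theorem holds in odd dimensions $d\ge7$.

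The odd-dimensional input to [Ku1] is a stable homology theorem of Botvinnik and Perlmutter for $d\ge9$. Lobo Fernandes [LF] has generalised that theorem to manifold triads of odd dimension $d\ge7$, and records that Krannich and Kupers had already extended it to dimension 7. Dimension 5 is left open in [LF]. We do not use these stable homology theorems.

**Theorem 1.1.** *Let $M$ be a compact connected smooth manifold of odd dimension $d\ge5$ with finite fundamental group. Then $\pi_kB\mathrm{Diff}_\partial(M)$ is finitely generated for all $k\ge2$.*

There is no assumption on orientability or on $\partial M$. To our knowledge the theorem is new for $D^5$ and $D^7$, and in every odd dimension when $\pi_1M\ne1$.

**Corollary 1.2.** *For every $d\neq4$, the spaces $B\mathrm{Diff}_\partial(D^d)$, $B\mathrm{Diff}(S^d)$, $B\mathrm{Top}(d)$ and $B\mathrm{PL}(d)$ have finite fundamental group and finitely generated higher homotopy groups.*

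**Corollary 1.3.** *Let $M$ be a closed connected smooth manifold of any dimension $d\ge5$ with finite fundamental group. Then $B\mathrm{Diff}(M)$ has finitely generated homotopy groups and is weakly equivalent to a CW complex with finite skeleta.*

The even-dimensional case of Corollary 1.3 is [BKK, Theorem A]. The corollary fails for some simply connected 4-manifolds (Baraglia, Lin) and for high-dimensional tori (Hatcher, Hsiang–Sharpe); see [BKK]. We prove nothing about $D^4$.

**Method.** For $d=2n+1$ we construct a fibre sequence of classifying spaces
$$|\mathcal U|\longrightarrow|\mathcal D|\longrightarrow|\mathcal C|.$$
Here $\mathcal C$ is a cobordism category of known homotopy type, $\mathcal D$ is a subcategory of cobordisms having only $n$-handles, and $\mathcal U$ is a category of handlebodies and embeddings. We show that $|\mathcal U|$, and hence $|\mathcal D|$, has finitely generated homology. We then show that a first infinitely generated homotopy group of diffeomorphisms would be visible in $H_*(|\mathcal D|)$. Manifolds of dimension $2n$ enter only up to $h$-cobordism, which is why $d=5$ is allowed.

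Combining cobordism categories with embedding calculus is due to Weiss and Kupers. Reduction to a 2-skeleton appears in work of Bustamante, Krannich and Kupers. Section 3 adapts ideas of [GRW]. The category $\mathcal D$ is modelled on the hermitian $Q$-construction of Karoubi and Giffen. Proving finite generation through twisted homological stability goes back to Dwyer, and Serre classes of FI-modules were applied to homotopy groups by Kupers and Miller.

**Conventions.** Manifolds are smooth and compact, and "f.g." means finitely generated. Categories are $\infty$-categories. A map is $k$-connected if its homotopy fibres are $(k-1)$-connected. Subquotients of virtually polycyclic groups are f.g.; we use this without comment.

## 2. Preliminaries

### 2.1. Embeddings and a reduction

Let $M$ be connected of dimension $d\ge5$, with finite fundamental group. Let $h,h_1,\dots,h_r$ be $d$-manifolds built from handles of index $\le q\le d-3$, relative to possibly empty parts of $\partial M$. The parts belonging to the $h_i$ are disjoint, and embeddings are fixed on these parts.

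**(E1)** For $r\ge2$, the cube $T\mapsto\mathrm{Emb}(\bigsqcup_{t\in T}h_t,M)$ is $(3-d+r(d-q-2))$-cartesian [GK, Theorem B].

**(E2)** The group $\pi_k\mathrm{Emb}(h,M)$ is f.g. for $k\ge2$ and virtually polycyclic for $k=1$.

Statement (E2) is a standard consequence of embedding calculus, as in [Ku1, BKK]. The tower converges. Its first stage and its layers are section spaces over finite CW pairs. Their fibres have these two finiteness properties, and the section spaces inherit them by induction over cells.

Isotopy extension and (E2), applied to dual handles, give the following.

**(E3)** If $M$ is obtained from $M'$ by attaching handles of index $\ge3$, then $\pi_k\mathrm{Diff}_\partial(M')\to\pi_k\mathrm{Diff}_\partial(M)$ has virtually polycyclic kernel for $k\ge0$ and f.g. cokernel for $k\ge1$.

From now on $d=2n+1$ with $n\ge2$. Let $N$ be the union of the handles of index $\le2$ in a handle decomposition of $M$. Put $Q=\partial N$. This is connected, with fundamental group $\pi=\pi_1M$. Choose a $2n$-cube $L\subset Q$ and put $P=Q\setminus\operatorname{int}L$.

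Both $N$ and $M$ are obtained from $P\times I$ by attaching handles of index $\ge3$. By general position, the 2-dimensional spine of $N$ can be pushed off itself and into $P\times I$. So there is an embedding $j$ such that
$$N\xrightarrow{\,j\,}P\times I\subset N\quad\text{is isotopic to the identity.}\tag{1}$$
By (E3), Theorem 1.1 follows from the next statement.

**Theorem 2.1.** *The abelian group $\pi_k\mathrm{Diff}_\partial(P\times I)$ is f.g. for all $k\ge0$.*

### 2.2. FI-modules

An FI-group is a functor from finite sets and injections to groups, and an FI-module is an abelian one. Write $A_g$ for the value on $\{1,\dots,g\}$ and $A_\infty=\operatorname{colim}A_g$. Finitely generated FI-modules form a Serre class [CEFN]. This class is closed under tensor products and under $A\mapsto(g\mapsto A_{mg})$.

Call an FI-group **tame** if it has a finite subnormal series of FI-subgroups whose factors are f.g. FI-modules. Tameness passes to subgroups, quotients and extensions. Constant polycyclic FI-groups are tame. A tame FI-group has polycyclic values and is generated in bounded degree.

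**Lemma 2.2.**

(a) *If $H$ is tame and $A$ is a f.g. FI-module with a compatible $H$-action, then each $H_q(H;A)$ is a f.g. FI-module.*

(b) *Let $Y$ be a functor from FI to the homotopy category of based connected spaces. If $\pi_1Y$ is tame and the higher homotopy groups are f.g. FI-modules, then so is each $H_q(Y)$.*

*Proof.* Let $B$ be a f.g. FI-module and $m\ge1$. We claim that $H_q(K(B,m);A)$ is a f.g. FI-module, where the coefficients may be twisted if $m=1$.

Resolve $B$ by finite sums of the FI-modules $\mathbb Z[\mathrm{Inj}(k,-)]$. Shift the resolution by $m-1$, apply Dold–Kan, and take classifying spaces levelwise. This presents $K(B_g,m)$ as the realisation of tori $(S^1)^{O_p(g)}$, where each $O_p$ is a finite union of representable FI-sets. The cellular $i$-chains of such a torus are a sum of copies of $A_g$ indexed by the $i$-element subsets of $O_p(g)$. They form a f.g. FI-module, and the claim follows from the spectral sequence of the realisation.

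Now (a) follows from the Hochschild–Serre spectral sequence. Part (b) follows from the claim, part (a), and the Serre spectral sequences of the Whitehead tower. ∎

### 2.3. Stable homology of unitary groups

Let $R$ be a ring with involution that is free of finite rank over $\mathbb Z$. Let $U_g(R)$ be the isometry group of the hyperbolic $(-1)^n$-quadratic module $\mathbb H^g$. Call an increasing sequence of subgroups $\Sigma_g\subset\Gamma_g\subset U_g(R)$ **admissible** if, for large $g$,
$$U_g(R)/\Gamma_g\to U_{g+1}(R)/\Gamma_{g+1}$$
is a bijection of finite sets.

Put $\Lambda=\mathbb Z\pi$, with the involution twisted by the orientation character $w$. For the exchange involution, $U_g(\Lambda\times\Lambda^{op})=GL_{2g}(\Lambda)$. Taking products of rings, we see that $GL_{2g}(\Lambda)^p$ is admissible, and so is its product with an admissible sequence.

**Lemma 2.3.** *Let $\Gamma$ be admissible. Let $A$ be a f.g. FI-module whose $\Sigma_g$-actions extend to compatible $\Gamma_g$-actions. Then $H_q(\Gamma_\infty;A_\infty)$ is f.g. for all $q$.*

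*Proof.* For large $g$ the group $\Gamma_g$ is arithmetic, so $H_q(\Gamma_g;A_g)$ is f.g. by Borel–Serre. It suffices to prove that these groups stabilise.

Let $HU_g$ be the semi-simplicial set of isometric embeddings $\mathbb H^{p+1}\to\mathbb H^g$. The ring $R$ has finite unitary stable rank. Hence there is a constant $c$ such that $HU_g$ is $\lfloor(g-c)/2\rfloor$-connected and $U_g(R)$ is transitive on its $p$-simplices for $p\le g-c$ [MvdK, Fr].

Fix a large $g_0$ and regard $\coprod_{m\ge0}B\Gamma_{g_0+m}$ as a graded module over $\coprod_kB\Sigma_k$. Its space of destabilisations in degree $m$ has $p$-simplices $\Gamma_{g_0+m}/\Gamma_{g_0+m-p-1}$ for $p<m$. By admissibility this is the $(m-1)$-skeleton of $HU_{g_0+m}$, so it is $(\lfloor m/2\rfloor-1)$-connected.

Under this hypothesis, [Kr, Theorem C] gives stability for every coefficient system of finite degree. A coefficient system here is a compatible sequence of modules in which $\Sigma_k$ fixes the image of the $k$-fold stabilisation, so $A$ is one. The map from $A$ to its shift has eventually zero kernel, by Noetherianity, and its cokernel is generated in lower degree than $A$. By induction, $A$ has finite degree. ∎

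## 3. The cobordism category

Put $\xi=\mathbb R\oplus TQ$. A $\theta$-structure on a $d$-manifold $W$ is a bundle map $TW\to\xi$. On a $2n$-manifold $X$ it is a bundle map $\mathbb R\oplus TX\to\xi$. Fix a frame of $\xi$ at a base point, so that framings determine $\theta$-structures. Let $X_0$ be $Q$ with a $\theta$-structure that is homotopic to $\mathrm{id}_\xi$ and is the standard framing on $L$.

Let $\mathrm{Cob}$ have as objects the closed $2n$-dimensional $\theta$-manifolds containing $L$. Its morphisms are the $\theta$-cobordisms that contain the strip $L\times I$ and are $(n-1)$-connected relative to their outgoing boundary. Write $X^\circ$ and $W^\circ$ for the complements of $\operatorname{int}L$ and $\operatorname{int}L\times I$. The mapping spaces are
$$\mathrm{Cob}(X,Y)\simeq\coprod_{[W]}\mathrm{Bun}_\partial(TW^\circ,\xi)/\!\!/\mathrm{Diff}_\partial(W^\circ).$$

By [GMTW] and [GRW, §2 and Theorem 3.1],
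$$|\mathrm{Cob}|\simeq\Omega^{\infty-1}Q^{-\xi}.\tag{2}$$
The latter theorem says that requiring morphisms to be $\kappa$-connected relative to the outgoing boundary does not change the classifying space, provided $2\kappa\le d-2$ and $L$ has only handles of index $<d-\kappa-1$. It holds in both parities of $d$. We have taken $\kappa=n-1$.

A **system of handles** on $X$ is a finite disjoint union $h$ of handles of index $\le n$, attached to $X^\circ$, with a $\theta$-structure extending that of $X$. Its trace is $n$-connected relative to its outgoing boundary. A $\theta$-embedding or $\theta$-immersion includes a homotopy of $\theta$-structures and is fixed on the attaching region. For a morphism $W\colon X\to Y$ we use three standard facts.

**(H1)** By Smale–Hirsch theory, $\mathrm{Imm}^\theta(h,W^\circ)$ is equivalent to the space of homotopy lifts of $h\to Q$ to $W^\circ$, relative to the attaching region. Since $2n<d$, every component contains embeddings.

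**(H2)** By isotopy extension, the space of factorisations of $W$ through the trace of $h$ is $\mathrm{Emb}^\theta(h,W^\circ)$. The second factor is the complement $C$ of the handles. The map $C\to W$ is $n$-connected, so $C$ is always a morphism.

**(H3)** The equivalences of $\mathrm{Cob}$ are the $h$-cobordisms.

For (H3), $h$-cobordisms of dimension $\ge5$ are invertible [St]. Given $W\cup W'\cong X\times I$, extend the strip across $W'$ so that the whole framed arc is homotopic, hence isotopic, to the standard one. The product $\theta$-structure restricts to the given one on $W$ up to relative homotopy, because $X\cup(L\times I)\to W$ is an equivalence. So every $h$-cobordism has a left inverse that is again an $h$-cobordism. The converse is formal.

Let $\mathcal P$ be the poset of nonempty finite subsets of $\mathbb N$. It is contractible.

**Lemma 3.1.** *Let $h_1,h_2,\dots$ be systems of handles on $X$ with disjoint attaching regions. For each $i$, choose a nonempty set of components of $\mathrm{Imm}^\theta(h_i,W^\circ)$. Let $F(\sigma)$ be the space of $\theta$-embeddings of $\bigsqcup_{i\in\sigma}h_i$ whose restrictions lie in the chosen components. Then $\operatorname{hocolim}_{\mathcal P^{op}}F$ is weakly contractible.*

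*Proof.* Replace handles by their normally framed cores. Disjointness is then an open condition, and it is generic since $2n<d$. The homotopy colimit is the realisation of the semi-simplicial space $\coprod_{|\sigma|=p+1}F(\sigma)$. Its points are convex combinations $\sum t_i\phi_i$ of disjoint embeddings $\phi_i\in F(\{i\})$. It is nonempty by (H1).

A map $s\mapsto\sum t_i(s)\phi_i(s)$ from a sphere involves finitely many indices. Replace $t_i$ by $\max(t_i-\varepsilon,0)$ and renormalise, so that $\phi_i$ is defined near the support of $t_i$. Choose a finite open cover $\{O_\alpha\}$ of the sphere, distinct unused indices $i_\alpha$, and $\psi_\alpha\in F(\{i_\alpha\})$ missing $\phi_i(s)$ whenever $s\in\overline{O}_\alpha\cap\operatorname{supp}t_i$. Perturb the $\psi_\alpha$ to be pairwise disjoint.

For a partition of unity $u_\alpha$, linear interpolation deforms the map to $\sum u_\alpha(s)\psi_\alpha$. This lies in a single simplex. ∎

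Let $\mathcal C_j\subset\mathrm{Cob}$ be the full subcategory on those $X$ for which $X\to Q$ is $j$-connected. Put $\mathcal C=\mathcal C_n$. The following variant of [GRW, Theorem 4.1] allows $L$ to be a disc.

**Proposition 3.2.** $|\mathcal C|\simeq|\mathrm{Cob}|$.

*Proof.* We have $\mathcal C_0=\mathrm{Cob}$. By Quillen's Theorem A, it suffices to show that $|Y\downarrow\mathcal C_j|$ is contractible for $1\le j\le n$ and $Y\in\mathcal C_{j-1}$.

The map $Y\to Q$ can be made $j$-connected by attaching finitely many $j$-cells. Their attaching spheres embed disjointly in $Y^\circ$. The trivialisation of $\xi$ over each cell destabilises to a normal framing, because $O(d)/O(d-j)$ is $(j-1)$-connected. So there is a system $h$ of $j$-handles whose trace is $j$-connected over $Q$.

Choose disjoint thinner parallel copies $h_1,h_2,\ldots\subset h$. For $\sigma\in\mathcal P$, the trace of $\bigsqcup_{i\in\sigma}h_i$ is $j$-connected over $Q$, and hence so is its outgoing boundary. These nested traces define a functor $f\colon\mathcal P\to(Y\downarrow\mathcal C_j)$.

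For $W\colon Y\to X$ with $X\in\mathcal C_j$, the map $W^\circ\to Q$ is $j$-connected. So each $h_i$ has a $\theta$-immersion in $W^\circ$, by (H1). By (H2) and Lemma 3.1, $|f\downarrow W|$ is contractible. Theorem A gives $|Y\downarrow\mathcal C_j|\simeq|\mathcal P|\simeq *$. ∎

Every morphism $W$ of $\mathcal C$ is $n$-connected over $Q$, and hence $(n-1)$-connected relative to both ends. All objects and morphisms of $\mathcal C$ have fundamental group $\pi$, and their homology is taken with coefficients in $\Lambda$. For an object or morphism $Z$, put
$$K(Z)=\pi_{n+1}(Q,Z)=H_{n+1}(Q,Z).$$

## 4. A fibre sequence

### 4.1. Stabilisation

Let $\mathcal B$ be the category of $(n-1)$-connected $2n$-manifolds with boundary $\partial I^{2n}$, and $(n-1)$-connected cobordisms that are trivial on the boundary. All carry framings of rank $d$ that are standard near the boundary.

Gluing along little cubes makes $\mathcal B$ an $E_{2n}$-monoidal category, with unit $\mathbf 1=I^{2n}$. It acts on $\mathcal C$: insert objects of $\mathcal B$ into little cubes in $L$, and take a further little cube as the new $L$. We write $\otimes$ for both operations.

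Cut $\mathrm{id}_{\mathbf 1}$ between a cancelling pair of handles of indices $n$ and $n+1$. This gives
$$\mathbf 1\xrightarrow{a}E\xrightarrow{b}\mathbf 1,\qquad ba\simeq\mathrm{id},\qquad E\cong(S^n\times S^n)\setminus\operatorname{int}D^{2n}.$$
There is a hyperbolic basis $e,f$ of $\pi_nE$ such that $f$ dies in $a$ and $e$ dies in $b$. Put $S=E\otimes-$ and $X_g=S^gX_0$. We obtain natural transformations $a^r\colon\mathrm{id}\to S^r$ and $b^r\colon S^r\to\mathrm{id}$.

Call $W\colon X\to Y$ **positive** if $H_*(W,X)$ is free and concentrated in degree $n$. Call it **negative** if the same holds for $H_*(W,Y)$. By duality, $W$ is negative exactly when $H_*(W,X)$ is free and concentrated in degree $n+1$. Both classes contain the equivalences and are closed under composition.

**Lemma 4.1.** *Let $W\colon X\to Y$ be a morphism of $\mathcal C$.*

(a) *For $x_1,\dots,x_r\in K(W)$ there is a factorisation $W\simeq C\circ a^r$ taking $e_i$ to $x_i$. If $W$ is positive and the $x_i$ lift a basis of $H_n(W,X)$, then $C$ is an equivalence. The time-reversed statements hold for $b^r$ and negative morphisms.*

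(b) *There is a tuple $x$ such that $C$ is negative in every such factorisation.*

(c) *If $W$ is positive and $V\circ W$ is negative, then $V$ is negative.*

*Proof.* Note that $K(W)\to H_n(W,X)$ is onto, as $H_n(Q,X)=0$.

(a) The factorisation exists by (H1) and (H2). By excision, $H_*(C,S^rX)=H_*(W,a^r)$. If this vanishes, then $C$ is an $h$-cobordism by duality, and (H3) applies. For the reversed statement, attach handles to the other end.

(b) Let the $x_i$ lift generators of $H_n(W,X)$. Then $H_i(C,S^rX)=0$ for $i\le n$. By duality, the cohomology of this pair vanishes above degree $n+1$ with all coefficients. So its homology is stably free and concentrated in degree $n+1$ [Wa, Lemma 2.3]. This module depends only on $x$. Appending zeros to $x$ adds free summands, and so makes it free.

(c) Let $Z=W\cup_YV$. The sequence of the triple $(Z,W,X)$ reduces to
$$0\to H_{n+1}(Z,X)\to H_{n+1}(V,Y)\to H_n(W,X)\to0.\qquad∎$$

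Let $\mathcal D\subset\mathcal C$ consist of the objects equivalent to some $X_g$ and the positive morphisms between them. By Lemma 4.1(a), a positive morphism with source in $\mathcal D$ lies in $\mathcal D$. Let $\mathcal U\subset(\mathcal D\downarrow X_0)$ be the full subcategory on the negative morphisms $Z\to X_0$.

### 4.2. The fibre of $|\mathcal D|\to|\mathcal C|$

**Lemma 4.2.** *The functor $\Phi(Y)=|\mathcal D\downarrow Y|$ sends every morphism of $\mathcal C$ to an equivalence.*

*Proof.* By Lemma 4.1, every morphism is a composite of $a$'s, $b$'s and equivalences. Since $ba\simeq\mathrm{id}$, it suffices to show that $\Phi(a_Y)$ has a right inverse.

An endofunctor $T$ of $\mathcal C$ preserving $\mathcal D$ induces maps $T_*\colon\Phi(Y)\to\Phi(TY)$, natural in $Y$. If $\nu\colon\mathrm{id}\to T$ has positive components, these components give a homotopy
$$T_*\simeq\Phi(\nu_Y).\tag{3}$$
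In particular $S_*\simeq\Phi(a_Y)$.

The object $E$ has a dual $E^*$, with the usual bent cylinders $\eta\colon\mathbf 1\to E\otimes E^*$ and $\epsilon\colon E^*\otimes E\to\mathbf 1$. To construct them, insert $E\times I$ along an arc in the plane spanned by time and the first cube coordinate, rotating its framing to agree with the ambient one. Straightening a zigzag gives $(E\otimes\epsilon)(\eta\otimes E)\simeq\mathrm{id}_E$. The cobordism $\eta\cong E\times I$ consists of two $n$-handles, so it acts by positive morphisms.

Put $T=E\otimes E^*\otimes-$. It preserves positive morphisms, and it preserves $\mathcal D$ because $\eta_X$ is positive. Define
$$\eta'=(E\otimes a\otimes E^*)\eta\colon\mathrm{id}\to ST,\qquad\epsilon'=b\otimes\epsilon\colon TS\to\mathrm{id}.$$
Then $\eta'$ has positive components and $S\epsilon'_Y\circ\eta'_{SY}\simeq\mathrm{id}$. By (3),
$$S_*\circ\Phi(\epsilon'_Y)\circ T_*\simeq\Phi(S\epsilon'_Y)\circ(ST)_*\simeq\Phi(S\epsilon'_Y\circ\eta'_{SY})\simeq\mathrm{id}_{\Phi(SY)}.\qquad∎$$

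**Lemma 4.3.** $|\mathcal U|\simeq\Phi(X_0)$.

*Proof.* Fix $W\colon X\to X_0$ with $X\in\mathcal D$, and let $\mathcal H=(W\downarrow\mathcal U)$. Its objects are the factorisations $X\to Z\to X_0$ of $W$ into a positive and a negative morphism. Its morphisms are positive morphisms between the middle objects, compatible with the factorisations. By Theorem A, it suffices to show that $|\mathcal H|$ is contractible.

Choose a tuple $x$ of length $r$ as in Lemma 4.1(b). For $\sigma\in\mathcal P$, let $S^\sigma$ insert one block of $r$ copies of $E$ for each element of $\sigma$. This is functorial in $\sigma$ via $a$.

Let $\mathcal H'\to\mathcal H\times\mathcal P$ be the following right fibration. Its fibre over $(Z,\sigma)$ is the space of factorisations of $V\colon Z\to X_0$ through $Z\to S^\sigma Z$ in which every block represents $x$ in $K(W)$. The map $K(V)\to K(W)$ is onto, because $V\to W$ is $n$-connected. So Lemma 3.1 shows that the cartesian fibration $\mathcal H'\to\mathcal H$ has weakly contractible fibres. It is therefore an equivalence on classifying spaces.

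By the choice of $x$ and Lemma 4.1(c), the factorisations of $W$ through $S^\sigma Z$ and through $S^\sigma X$ also lie in $\mathcal H$. We thus have natural transformations
$$Z\longrightarrow S^\sigma Z\longleftarrow S^\sigma X$$
of functors $\mathcal H'\to\mathcal H$. The last functor factors through the category of pairs consisting of $\sigma$ and a factorisation of $W$ through $S^\sigma X$ whose blocks represent $x$. That category is weakly contractible by Lemma 3.1. So the equivalence $|\mathcal H'|\to|\mathcal H|$ is null-homotopic. ∎

Quillen's Theorem B, Lemmas 4.2 and 4.3, Proposition 3.2 and (2) now give the fibre sequence.

**Theorem 4.4.** *There is a fibre sequence $|\mathcal U|\to|\mathcal D|\to\Omega^{\infty-1}Q^{-\xi}$.*

### 4.3. Chains of morphisms

Consider a chain $Z_0\xrightarrow{W_1}\cdots\xrightarrow{W_p}Z_p$ in $\mathcal D$ or $\mathcal U$. A **marking** consists of a basis of each $H_n(W_i,Z_{i-1})$. For $\mathcal U$ it also includes a basis of $H_n(V_0,X_0)$, where $V_0\colon Z_0\to X_0$ is the structure morphism.

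The **standard chains** are $X_{g_0}\to\dots\to X_{g_p}$ for $g_0\le\dots\le g_p$, with powers of $a$ as morphisms. For $\mathcal U$ the structure morphisms are powers of $b$.

**Lemma 4.5.** *Every marked chain is equivalent to a standard chain with its standard marking. For $\mathcal D$, the equivalence $Z_0\simeq X_{g_0}$ can be prescribed.*

*Proof.* For $\mathcal D$, apply Lemma 4.1(a) repeatedly. For $\mathcal U$, its time-reversed form puts $V_0$ in standard form. It remains to treat a marked morphism $W$ of $\mathcal U$ out of an object $V\colon Z\to X_0$. We must show that it is equivalent, under that object, to $a^r\colon(Z,V)\to(S^rZ,Vb^r)$.

The map $K(Z)\to K(V)$ is onto, since $V$ is negative. So the given basis lifts to elements of $K(W)$ that vanish in $K(V)$. By Lemma 4.1(a), our morphism is then given by a $\theta$-embedding $\phi\colon a^r_Z\to V$ taking each $e_i$ to zero. The standard morphism is given by another such embedding $\phi_0$. By (H1) they are regularly homotopic as $\theta$-immersions.

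A generic regular homotopy of the $n$-dimensional cores is a sequence of isotopies and crossing changes. A crossing change from $\phi_-$ to $\phi_+$ takes place near a short arc joining two points on the cores of $\phi_-$. Since $\pi_1Z\to\pi_1V$ is onto and $n+2<d$, an ambient isotopy fixing the cores moves this arc into the image of $\phi_-$. Hence $\phi_+$ is isotopic to $\phi_-\circ u$, for a self-embedding $u$ of $a^r_Z$ that is regularly homotopic to the identity relative to $Z$. The regular homotopy supplies the $\theta$-structure on $u$.

The complement of $u$ is an $h$-cobordism, and $u$ preserves the marking. So $\phi_-$ and $\phi_+$ define equivalent marked morphisms. ∎

## 5. Automorphisms of $X_g$

Ordered configuration spaces of cubes in $L$ are simply connected. So for a diagram $c$ in $\mathcal B$, the component of $c^{\otimes T}\otimes X_0$ in the space of diagrams in $\mathcal C$ is a functor from FI to the based homotopy category. Its $\Sigma_g$-action comes from the homomorphism $\Sigma_g\to\pi_1$ given by moving cubes. Components of mapping spaces are FI-objects in the same way.

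In particular $G_g=\pi_0\mathrm{Aut}_{\mathcal C}(X_g)$ is an FI-group. Its elements are $\theta$-$h$-cobordisms from $X_g$ to itself.

**Lemma 5.1.** *Let $J$ be a tensor product of copies of $\mathrm{id}_E$, $a$ and $b$. Let $\mathcal M_T$ be the component of $J^{\otimes T}\otimes X_0$ in its mapping space. For $k\ge1$, the group $\pi_k\mathcal M_T$ is abelian. As an FI-module it is the sum of the constant module $\pi_k\mathcal M_\emptyset$ and a f.g. FI-module.*

*Proof.* The collar inclusions $E\times I\subset a$ and $E\times I\subset b$ have sections up to isotopy, given by neighbourhoods of the spheres $e$ and $f$. So $\mathcal M_T$ is a retract of the identity component of some $\mathrm{Aut}(X_m)$, and its fundamental group is abelian.

Write $J\colon E^{\otimes r}\to E^{\otimes s}$. Then $b^sJa^r\simeq\mathrm{id}_{\mathbf 1}$. Composing with $a^r$ and $b^s$ in the factors indexed by $T\setminus T'$ gives a cube of maps $\mathcal M_T\to\mathcal M_{T'}$. These are retractions of the FI-structure maps, and they commute with the structure maps in the other factors. Therefore
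$$\pi_k\mathcal M_T=\bigoplus_{T'\subset T}\pi_kF_{T'},$$
where $F_{T'}$ is the total homotopy fibre of the subcube on the subsets of $T'$.

By isotopy extension, the fibre of $\mathcal M_T\to\mathcal M_\emptyset$ is a union of components of $\mathrm{Emb}^\theta(\bigsqcup_{t\in T}h_t,P\times I)$. Here $h_t$ consists of $r+s$ handles of index $n$. By (E2) and the corresponding fact for spaces of bundle maps, $\pi_kF_T$ is f.g. for $T\ne\emptyset$. By (E1) it vanishes for large $|T|$, since $d-n-2\ge1$. The $\theta$-structures do not affect this, as they contribute a cartesian cube of products. ∎

The map $X_g\to Q$ is a degree one normal map. Its surgery kernel $K(X_g)$ is the quadratic module $\mathbb H^g$, with basis $e_i,f_i$. Normal $h$-cobordisms preserve the quadratic structure [Wa, Lemma 5.7], so we get a homomorphism $G_g\to U_g(\Lambda)$. Let $\Gamma_g$ be its image and $I_g$ its kernel.

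We use that for finite $\pi$ the Whitehead group and the $L$-groups of $\Lambda$ are f.g., and that the odd $L$-groups are finite [HT].

**Lemma 5.2.** *The FI-group $I$ is tame.*

*Proof.* *Step 1: section spaces.* The FI-groups
$$\pi_1\mathrm{Bun}_\partial(\mathbb R\oplus TX_g^\circ,\xi)\quad\text{and}\quad\pi_1\mathrm{Map}_\partial(X_g^\circ,G/O)$$
are tame. Indeed, restriction to the $2g$ standard spheres maps them to $\pi_{n+1}(F)^{2g}$, where $F$ is the frame bundle of $\xi$ or $G/O$. The kernel is the image of the group for $g=0$, which is polycyclic.

The first of these groups surjects onto the kernel of the homomorphism that forgets the $\theta$-structure on an $h$-cobordism. So we may forget $\theta$-structures.

*Step 2: surgery.* An element of $I_g$ acts trivially on $\pi$. Its torsion and its induced self-equivalence therefore define a homomorphism to $\mathrm{Wh}(\pi)\times\pi_0\mathrm{hAut}_\partial(X_g^\circ)$. The $h$-cobordisms in the kernel come from the structure group in the surgery exact sequence
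$$L^s_{d+1}(\Lambda)\to\mathcal S^s_\partial(X_g^\circ\times I)\to\pi_1\mathrm{Map}_\partial(X_g^\circ,G/O).$$
This is available because $d\ge5$ [Wa, §10], and it is a sequence of FI-groups under stacking. So the structure group is tame.

*Step 3: homotopy groups.* Put $Y_g=P\vee\bigvee_{2g}S^n\simeq X_g^\circ$. The homotopy fibre of $Y_g\to P$ is a wedge of $2g$ copies of $S^n\wedge(\Omega P)_+$, a simply connected suspension of finite type. By the Hilton–Milnor theorem, $\pi_iY_g$ is a f.g. FI-module for $i\ge2$.

The kernel of $\pi_0\mathrm{hAut}_\partial(X_g^\circ)\to\pi_0\mathrm{hAut}_*(Y_g)$ is a quotient of $\pi_{2n}Y_g$, so it is tame.

The group $I_g$ acts trivially on $H_*(X_g)=H_*(Q)\oplus K(X_g)$, because this splitting is natural for degree one maps. It also acts trivially on $H_*(X_g^\circ)$, since the only new classes come from the boundary sphere. It remains to show that the group $\mathcal E_g$ of based self-equivalences of $Y_g$ inducing the identity on $\pi_1$ and $H_*(-;\Lambda)$ is tame.

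*Step 4: obstruction theory.* Let $\mathcal E^i_g$ consist of the classes with a representative fixing the $i$-skeleton. Then $\mathcal E^1=\mathcal E$, and $\mathcal E^i$ is trivial for large $i$, independently of $g$. For $i\ge2$, consider the group of representatives of elements of $\mathcal E^{i-1}_g$, up to homotopy relative to the $(i-1)$-skeleton. The difference cochain with the identity satisfies
$$\delta(u)\in\mathrm{Hom}_\Lambda(C_i(Y_g),\pi_iY_g),\qquad\delta(uv)=\delta(u)+u_*\delta(v).$$
Its composite with the Hurewicz map is a homomorphism, since $u$ acts trivially on homology. On the kernel of that composite, $\delta$ itself is a homomorphism, because the Hurewicz kernel comes from the $(i-1)$-skeleton and so is fixed by $u$. If $\delta(u)=0$, then $[u]\in\mathcal E^i_g$.

The targets of these two homomorphisms are FI-modules by extension by zero. They are finite sums of copies of $A_g$ and $\mathbb Z^g\otimes A_g$, where $A_g$ is $H_i(Y_g;\Lambda)$ or $\pi_iY_g$. So they are f.g., and descending induction on $i$ shows that $\mathcal E$ is tame. ∎

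**Lemma 5.3.** *The sequence $\Gamma$ is admissible. There is a $g_0$ such that $G_{g_0}$ is f.g. and $G_g$ is generated by $\Sigma_g$ and the image of $G_{g_0}$ for all $g\ge g_0$.*

*Proof.* Let $g\ge2$ and $v\in K(X_{g-1})$. Apply Lemma 4.1(a) to $a\colon X_{g-1}\to X_g$ and $x=e_g+v$. We get an element of $\Gamma_g$ that fixes $f_g$, is the identity on $f_g^\perp/f_g$, and sends $e_g$ to $e_g+v$ modulo $f_g$.

The isometries with the first two properties are the Eichler transformations at $f_g$. They form a central extension of $\mathbb H^{g-1}$ by $\{z-(-1)^n\bar z: z\in\Lambda\}$, with commutator pairing $\lambda(v,v')-\lambda(v',v)$. This pairing is onto, so a subgroup surjecting onto $\mathbb H^{g-1}$ is the whole group.

By permutations and time reversal, $\Gamma_g$ contains the Eichler transformations at every $f_i$ and $e_i$. Hence it contains the elementary group $EU_g$.

For large $g$, the quotient $U_g(\Lambda)/EU_g$ is an abelian group independent of $g$ [BPT]. It is f.g. because $U_g(\Lambda)$ is arithmetic. So its subgroups $\Gamma_g/EU_g$ stabilise.

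Applying Lemma 4.1(a) to $a^g\colon X_0\to X_g$ shows that the stabiliser in $\Gamma_g$ of the Lagrangian $\langle f_1,\dots,f_g\rangle$ surjects onto $GL_g(\Lambda)$. Thus $\Gamma_g$ contains the full stabiliser of this Lagrangian. The quotient of $U_\infty(\Lambda)$ by these stabilisers and one flip, which has finite order, is the finite group $L^h_{2n+1}(\Lambda)$ [Wa, §§6, 17D]. So $\Gamma$ is admissible.

The last assertion follows from the stabilisation of $\Gamma_g/EU_g$, the tameness of $I$, and the fact that each elementary generator involves at most two indices. ∎

**Lemma 5.4.** *For $\gamma\in G_g$ and $k\ge1$, the endomorphism $\gamma-1$ of $\pi_k\mathrm{Aut}(X_g)$ has f.g. image.*

*Proof.* Put $W=X_g^\circ\times I$ and $D(-)=\pi_{k-1}\mathrm{Diff}_\partial(-)$. The forgetful map from $\pi_k\mathrm{Aut}(X_g)$ to the abelian group $D(W)$ has f.g. kernel, so we may work in $D(W)$. There $\gamma$ acts by extension along the $\theta$-embedding
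$$u\colon W\subset(\gamma^{-1})^\circ\cup W\cup\gamma^\circ\cong W.$$

Attaching $(n+1)$-handles to $W$ gives $P\times I$, and attaching further handles of index $\ge3$ gives $N$. By (1), $j\colon N\to P\times I\subset W$ is a section of $W\subset N$ up to isotopy. By (E3), $j_*\colon D(N)\to D(W)$ has f.g. cokernel. So it suffices to show that $(uj)_*-j_*$ has f.g. image.

Give $N$ the $\theta$-structure pulled back along $j$. Then $j$ and $uj$ are $\theta$-embeddings. As $W\to Q$ is 2-connected, their restrictions to the 0- and 1-handles are regularly homotopic, hence isotopic. We may assume that they agree there. By general position, we may also assume that they have disjoint images on the 2-handles.

Let $N'\subset N$ be obtained by replacing each 2-handle by two thinner parallel copies. There are two embeddings $i_1,i_2\colon N\to N'$, each isotopic to the identity inside $N$. By the previous paragraph there is an embedding $\psi\colon N'\to W$ with $\psi i_1\simeq uj$ and $\psi i_2\simeq j$.

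For $x\in D(N)$, the element $i_{1*}(x)\,i_{2*}(x)^{-1}$ lies in the kernel of $D(N')\to D(N)$. This kernel is virtually polycyclic by (E3), as $N$ is obtained from $N'$ by attaching 3-handles. Now apply $\psi_*$. ∎

## 6. Proof of Theorem 2.1

Let $\mathcal A$ be $\mathcal D$ or $\mathcal U$. Let $\mathcal A_p=\mathrm{Fun}([p],\mathcal A)^\simeq$ be its space of chains, so that $|\mathcal A_\bullet|\simeq|\mathcal A|$. By Lemma 4.5, $\pi_0\mathcal A_p$ is the monoid $O_p\cong\mathbb N^{p+1}$ of sequences $g_0\le\dots\le g_p$. Let $R^p_g\subset\mathcal A_p$ be the component indexed by
$$g\cdot(1,3,\dots,2p+1)\ \text{ for }\mathcal D,\qquad g\cdot(2,4,\dots,2p+2)\ \text{ for }\mathcal U.$$
These form an FI-object. Let $R^p_\infty$ be their telescope. Note that $R^p_0$ is $B\mathrm{Aut}(X_0)$ for $\mathcal D$ and is contractible for $\mathcal U$.

**Lemma 6.1.**

(a) *For $k\ge2$, the map from the constant FI-module $\pi_kR_0^p$ to $\pi_kR^p_g$ has f.g. kernel and cokernel.*

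(b) *The FI-group $\pi_1R_g^p$ surjects with tame kernel onto an admissible sequence.*

(c) *Let $k\ge2$. If $\pi_iR_0^p$ is f.g. for $2\le i<k$, then the Postnikov truncation $\tau_{<k}R^p_\infty$ has f.g. homology in every degree.*

*Proof.* Consider evaluation on objects, $R^p_g\to\prod_{i=0}^pB\mathrm{Aut}(Z_i)$. The base component of its fibre is a product of spaces covered by Lemma 5.1. So is the identity component of each $\mathrm{Aut}(Z_i)$.

Compare the long exact homotopy sequence with the one for $g=0$, working modulo f.g. FI-modules. The five lemma gives (a). The comparison also shows that the kernel of $\pi_1R_g^p\to\prod_i\pi_0\mathrm{Aut}(Z_i)$ is a f.g. FI-module, since it vanishes for $g=0$.

The action on markings, together with the action on $K(Z_0)$ in the case of $\mathcal D$, gives a homomorphism from $\pi_1R_g^p$ to
$$\Gamma_g\times GL_{2g}(\Lambda)^p\quad\text{or}\quad GL_{2g}(\Lambda)^{p+1},$$
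respectively. It is onto by Lemma 4.5, and its target is admissible by Lemma 5.3 and §2.3.

For a positive morphism $W\colon Z\to Z'$ of $\mathcal D$, the module $K(Z')$ has a natural filtration with quotients
$$H_{n+1}(W,Z')\cong H_n(W,Z)^*,\qquad K(Z),\qquad H_n(W,Z).$$
The time-reversed statement holds for negative morphisms. So the kernel of our homomorphism acts on each $K(Z_i)$ by block unitriangular matrices, with a fixed number of blocks whose sizes are fixed multiples of $g$. Such matrices form a tame FI-group. Together with Lemma 5.2 and the second paragraph, this proves (b).

For (c), take the cover of $\tau_{<k}R_g^p$ corresponding to the tame kernel. By (a) and Lemma 2.2(b), its homology groups are f.g. FI-modules. Apply Lemma 2.3 to the colimit of the spectral sequences of these covers. ∎

The next argument follows Quillen [Qu].

**Lemma 6.2.** *The groups $H_q(R^\bullet_\infty)$ form a simplicial quotient of $H_q(\mathcal A_\bullet)$, and there is a first-quadrant spectral sequence*
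$$E^2_{pq}=H_p\big(H_q(R^\bullet_\infty)\big)\Longrightarrow H_{p+q}(|\mathcal A|).$$

*Proof.* The simplicial monoid $O_\bullet$ is the nerve of $(\mathbb N,\le)$, so it is contractible. It is also the free commutative monoid on the based simplicial set $\Delta^1$. The arrow $a$, regarded as lying over $\mathbf 1$ via $b$ in the case of $\mathcal U$, therefore makes $A_\bullet=H_q(\mathcal A_\bullet)$ a simplicial module over $\mathbb Z[O_\bullet]$.

The module $A_p$ is $O_p$-graded. Hence $\mathrm{Tor}_*^{\mathbb Z[O_p]}(A_p,\mathbb Z)$ is the derived colimit of its graded pieces over the directed poset $\mathbb N^{p+1}$. It vanishes in positive degrees. In degree zero it is $H_q(R^p_\infty)$, by cofinality.

Since $\mathbb Z[O_\bullet]\to\mathbb Z$ is a weak equivalence, the two-sided bar construction gives
$$A_\bullet\simeq B(A_\bullet,\mathbb Z[O_\bullet],\mathbb Z[O_\bullet])\simeq B(A_\bullet,\mathbb Z[O_\bullet],\mathbb Z)\simeq H_q(R_\infty^\bullet).$$
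Insert this into the spectral sequence of the simplicial space $\mathcal A_\bullet$. ∎

**Proposition 6.3.** *The space $|\mathcal D|$ has f.g. homology in every degree.*

*Proof.* For $\mathcal U$, Lemma 6.1(c) applies for every $k$. So $|\mathcal U|$ has f.g. homology by Lemma 6.2. The spectrum $Q^{-\xi}$ is finite, so each component of $\Omega^{\infty-1}Q^{-\xi}$ has f.g. abelian homotopy groups, and hence has a CW model with finite skeleta. Apply the Serre spectral sequence to Theorem 4.4. ∎

*Proof of Theorem 2.1.* Take $\mathcal A=\mathcal D$. We show by induction on $k\ge2$ that
$$A=\pi_kB\mathrm{Aut}(X_0)$$
is f.g. Assume this in the degrees $2\le i<k$. By Lemma 6.1(c), $H_q(R^p_\infty)$ is f.g. for $q<k$. The same lemma shows that the two homology groups of the truncation are f.g. in the exact sequence
$$H_{k+1}(\tau_{<k}R^p_\infty)\to(\pi_kR^p_\infty)_{\pi_1}\to H_k(R^p_\infty)\to H_k(\tau_{<k}R^p_\infty)\to0.\tag{4}$$

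*Step 1: the coinvariants $(\pi_kR^0_\infty)_{G_\infty}$ are f.g.* If $B$ is a f.g. FI-module, the $\Sigma_\infty$-coinvariants of $B_\infty$ are f.g. So Lemma 6.1(a) and (4) show that $A=\pi_kR_0^1\to H_k(R^1_\infty)$ has f.g. cokernel.

The two face maps $R_0^1\to R_0^0$ are homotopic, since $R_0^1$ is a space of equivalences. Hence
$$d_0-d_1\colon H_k(R^1_\infty)\to H_k(R^0_\infty)$$
has f.g. image. Its cokernel is $E^2_{0k}$.

The later differentials into this position come from rows $q<k$, which are f.g. The group $E^\infty_{0k}$ is f.g. by Proposition 6.3. Thus $H_k(R^0_\infty)$ is f.g., and the claim follows from (4).

*Step 2: $A$ is f.g.* By Lemma 5.1, $A$ is a constant FI-submodule of $\pi_kR_g^0=\pi_{k-1}\mathrm{Aut}(X_g)$, with f.g. quotient. Take $g_0$ as in Lemma 5.3, and let $A^0\subset A$ be the subgroup fixed by $G_{g_0}$ inside $\pi_kR^0_{g_0}$. Applying Lemma 5.4 to a finite generating set of $G_{g_0}$ shows that $A/A^0$ is f.g.

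The group $\Sigma_g$ fixes $A$. So $G_g$ fixes $A^0$ for all $g\ge g_0$, by Lemma 5.3, and therefore for all $g$, because the structure maps of $\pi_kR^0_g$ are injective. Thus $B_g=\pi_kR^0_g/A^0$ is a f.g. FI-module with a compatible $G$-action, and there is an exact sequence
$$H_1(G_\infty;B_\infty)\to A^0\to(\pi_kR^0_\infty)_{G_\infty}.$$
The right-hand group is f.g. by Step 1. The left-hand group is f.g. by Lemmas 2.2(a) and 2.3, applied to the Hochschild–Serre spectral sequence of $I\to G\to\Gamma$. So $A^0$, and hence $A$, is f.g. This completes the induction.

Finally, forgetting $\theta$-structures is a map of monoids under stacking. For $k\ge1$ it gives an exact sequence of groups
$$\pi_k\mathrm{Aut}(X_0)\to\pi_{k-1}\mathrm{Diff}_\partial(P\times I)\to\pi_k\mathrm{Bun}_\partial(\mathbb R\oplus TP,\xi).$$
The first group is f.g. and the last is polycyclic. This proves Theorem 2.1, and with it Theorem 1.1. ∎

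## 7. The corollaries

*Proof of Corollary 1.2.* By [Ku1], only $d=5,7$ remain. For discs, use Theorem 1.1 and the finiteness of $\pi_0\mathrm{Diff}_\partial(D^d)\cong\Theta_{d+1}$. For spheres, use $\mathrm{Diff}(S^d)\simeq O(d+1)\times\mathrm{Diff}_\partial(D^d)$.

Let CAT be Top or PL. For $d\ge5$, smoothing theory shows that $\pi_i(\mathrm{CAT}(d)/O(d))$ is finite for $i\le d$ and equals $\pi_{i-d}B\mathrm{Diff}_\partial(D^d)$ for $i>d$; see [Ku1, §5.4]. Conclude using the fibration $\mathrm{CAT}(d)/O(d)\to BO(d)\to B\mathrm{CAT}(d)$. ∎

*Proof of Corollary 1.3.* The even-dimensional case is [BKK, Theorem A], so let $d$ be odd. A connected space with f.g. higher homotopy groups has a CW model with finite skeleta if its fundamental group is of type $F_\infty$ [DDK]. By Theorem 1.1, it therefore suffices to show that $\pi_0\mathrm{Diff}(M)$ is of type $F_\infty$. For $d\ge6$ this is [BKK, Theorem D(i)].

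For $d=5$ we follow the surgery strategy of Sullivan, Triantafillou and [BKK]. Concordance implies isotopy for handles of codimension $\ge3$ [Hu], so a diffeomorphism concordant to the identity is isotopic to one supported in $N$. The group $\pi_0\mathrm{Diff}_\partial(N)$ is f.g. abelian by (1) and Theorem 2.1. The concordance classes of diffeomorphisms homotopic to the identity form a quotient of the polycyclic group $\mathcal S^s_\partial(M\times I)$. Hence $\pi_0\mathrm{Diff}(M)\to\pi_0\mathrm{hAut}(M)$ has polycyclic kernel. It remains to show that its image is of type $F_\infty$.

Let $H$ be the group of based homotopy classes of simple self-equivalences of $M$ that induce the identity on $\pi$ and fix both the rational class $p_1$ and the twisted fundamental class. By [BKK, §2.1], $H$ is commensurable up to finite kernel with an arithmetic group, so it is of type $F_\infty$. The stabiliser in $H$ of $[\mathrm{id}]\in\mathcal S^s(M)$ maps with finite kernel onto a finite-index subgroup of our image. So it suffices to show that the $H$-orbit of $[\mathrm{id}]$ is finite.

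In dimension 5, the class $p_1$ determines a normal invariant up to finite ambiguity. So a finite-index subgroup of $H$ consists of maps $u$ that are normally cobordant to the identity. Let $x\in L^s_6(\Lambda)$ be the obstruction of such a cobordism. Gluing its two ends gives a closed $w$-oriented 6-manifold over $B\pi$.

By Novikov additivity, the intersection form of this manifold over $\mathbb R\pi$ has the same Witt class as $x$. This class is torsion, because the bordism group $\Omega_6(B\pi;w)$ is finite. The map from $L_6^s(\Lambda)$ to the real Witt group has finite kernel [HT]. Hence $x$ lies in the finite torsion subgroup of $L_6^s(\Lambda)$. Since $[u]=x\cdot[\mathrm{id}]$, the orbit is finite. ∎
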